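\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\im}{{\rm i}}
\def\<{\langle}
\def\>{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\begin{document}
\title{On convergence to a ground state for large solutions of the 1--D NLS with a trapping delta potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the defocusing Schr\"odinger equation on the line with an attractive $\delta$ potential and nonlinearity $|u|^{2p}u$. For sufficiently small $p>0$ we prove that every $H^1$ solution, of any size, converges locally in space and up to a phase to a single ground state or to zero. For every $p>0$ we prove that all ground states of positive frequency are asymptotically stable in $H^1$, with no spectral hypothesis. For small solutions and general nonlinearities we prove selection of the ground state in the range $p\le1/2$ left open by Cuccagna and Maeda.
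\end{abstract}

\section{Introduction}

The subject of this paper is the long time behavior of the solutions of
\begin{equation}\label{nls}
\im\dot u=Hu+f(u),\qquad f(u)=g(|u|^2)u,\qquad u(0)=u_0\in H^1(\R,\C),
\end{equation}
where $H=-\partial_x^2-2\delta(x)$ has domain
\[
D(H)=\{u\in H^1(\R)\cap H^2(\R\setminus\{0\}):\ u'(0^+)-u'(0^-)=-2u(0)\}.
\]
Every attractive $\delta$ potential reduces to this one by scaling. Except in Theorem \ref{thm:small} and its proof, we take
\begin{equation}\label{power}
g(s)=s^p,\qquad p>0 .
\end{equation}
Then \eqref{nls} is well posed in $H^1$, see \cite{FOO,KO}. It conserves the mass $\|u\|^2$ and the energy
\[
\mathcal E(u)=\|u'\|^2-2|u(0)|^2+\int\Phi(|u|^2),\qquad \Phi(s)=\frac{s^{p+1}}{p+1},
\]
so all solutions are global and bounded in $H^1$. Here and below
\[
\|u\|=\|u\|_{L^2},\qquad \|u\|_\gamma=\|e^{-\gamma|x|}u\|,\qquad \<u,v\>=\Re\int u\bar v,\qquad \<x\>=\sqrt{1+x^2}.
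\]

The ground states $e^{\im\omega t}Q_\omega$, $0\le\omega<1$, are explicit:
\begin{equation}\label{Q}
Q_\omega^{2p}=(p+1)(k^2-\omega),\qquad k(x)=\sqrt\omega\,\coth\big(p\sqrt\omega|x|+\operatorname{artanh}\sqrt\omega\big),
\end{equation}
with $k=(1+p|x|)^{-1}$ when $\omega=0$. We set $Q_1=0$. We have $k(0)=1$ and, for $x>0$,
\begin{equation}\label{k}
Q_\omega'=-kQ_\omega,\qquad k'=-p(k^2-\omega),\qquad \max\{\sqrt\omega,(1+px)^{-1}\}\le k\le1 .
\end{equation}
In particular $Q_\omega\le Q_0$, and $Q_0\in H^1$ when $p<2$.

Cuccagna and Maeda \cite{CM} proved, for all $p>0$, that \emph{small} solutions approach the set of small ground states in an averaged local sense. For $p>1/2$ they proved that one ground state is selected. Our first result removes the smallness of the ground state.

\begin{theorem}\label{thm:stab}
Assume \eqref{power} and let $\omega_*\in(0,1)$. There are $\epsilon_0,\gamma,C>0$ such that, if $\epsilon:=\|u_0-Q_{\omega_*}\|_{H^1}<\epsilon_0$, then for all $t\ge 0$
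\begin{equation}\label{dec}
u(t)=e^{\im\theta(t)}\big(Q_{\omega(t)}+\eta(t)\big)
\end{equation}
with $|\omega(t)-\omega_*|+\|\eta(t)\|_{H^1}\le C\epsilon$ and
\begin{equation}\label{int}
\int_0^\infty\big(\|\eta\|_\gamma^2+\|\eta_x\|_\gamma^2+|\dot\omega|+|\dot\theta-\omega|\big)\,dt\le C\epsilon^2 .
\end{equation}
As $t\to+\infty$, both $\omega(t)$ and $\theta(t)-\int_0^t\omega$ converge, and $\eta(t)\to0$ locally uniformly.
\end{theorem}

Our main result makes no assumption on the initial datum.

\begin{theorem}\label{thm:main}
There is $p_0>0$ with the following property. Assume \eqref{power} with $0<p\le p_0$. For every $u_0\in H^1(\R,\C)$ there are $\omega_+\in[0,1]$ and a real function $\theta$ such that
\begin{equation}\label{conv}
e^{-\im\theta(t)}u(t)\to Q_{\omega_+}\quad\text{locally uniformly in $x$ as }t\to+\infty .
\end{equation}
If $\mathcal E(u_0)<0$, then $Q_{\omega_+}\ne0$. If $0<\omega_+<1$, then \eqref{dec} holds for $t$ larger than some $T$, with the integrand of \eqref{int} in $L^1(T,\infty)$.
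\end{theorem}

\begin{remark}
One expects \eqref{conv} for all $p>0$. We have not been able to prove this, and we do not compute $p_0$. The smallness of $p$ is used in an essential way in Proposition \ref{prop:liou}. Our statements are local in space and do not describe the radiation.
\end{remark}

The last result concerns the setting of \cite{CM}, in which $g$ may have any sign:
\begin{equation}\label{gen}
g\in C([0,\infty),\R)\cap C^3((0,\infty)),\qquad |g^{(j)}(s)|\le Cs^{p-j}\quad(0<s\le1,\ 0\le j\le3).
\end{equation}
Let $\varphi=e^{-|x|}$. We recall two facts from \cite{CM}.
\begin{itemize}
\item There are $\gamma_0>0$ and a $C^1$ family $Q[z]$, defined for small $z\in\C$, with $HQ[z]+f(Q[z])=E(|z|^2)Q[z]$ and $E(0)=-1$. It is real for real $z$, and $Q[e^{\im\theta}z]=e^{\im\theta}Q[z]$. Its differential satisfies $\|e^{\gamma_0|x|}(DQ[z]w-w\varphi)\|_{H^1}\lesssim|z|^{2p}|w|$.
\item If $\epsilon=\|u_0\|_{H^1}$ is small, then $u=Q[z]+\xi$ for all $t\ge0$, with
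\begin{equation}\label{CMest}
\int\xi\varphi\,dx=0,\qquad |z|+\|\xi\|_{H^1}\lesssim\epsilon,\qquad\int_0^\infty\|\xi\|_\gamma^2\,dt<\infty .
\end{equation}
Any $\gamma>0$ may be prescribed here, the threshold for $\epsilon$ depending on $\gamma$, because the parameter $A$ in \cite[Sect.~2]{CM} can be taken arbitrarily large.
\end{itemize}

\begin{theorem}\label{thm:small}
Assume \eqref{gen} with any $p>0$, and let $\|u_0\|_{H^1}$ be small. Then $\|\xi(t)\|_\gamma\to0$ and $|z(t)|$ has a limit $r_+$ as $t\to+\infty$. If $r_+>0$, then for $t$ larger than some $T$ we can write $u=Q[\tilde z]+\tilde\eta$, where $\<\im\tilde\eta,DQ[\tilde z]w\>=0$ for all $w\in\C$ and $\tilde z-z\to0$, and
\[
\lim_{t\to+\infty}\tilde z(t)\,e^{\im\int_T^tE(|\tilde z(s)|^2)ds}\quad\text{exists.}
\]
\end{theorem}

This answers the question raised in \cite{CM} for $p\le 1/2$; when $r_+=0$ the corresponding limit is trivially $0$. Theorems \ref{thm:stab}, \ref{thm:main} and \ref{thm:small} are proved in Sects.~\ref{sec:stab}, \ref{sec:main} and \ref{sec:small} respectively.

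Small solutions of \eqref{nls} were studied for $p\ge2$ by Masaki, Murphy and Segata \cite{MMS1}. For smooth generic potentials and all powers they are treated in \cite{CM2}. The orthogonality condition in Theorem \ref{thm:small} comes from Gustafson, Nakanishi and Tsai \cite{GNT}. Orbital stability of $Q_\omega$ is due to Kaminaga and Ohta \cite{KO}.

The closest result to Theorem \ref{thm:stab} is \cite{MMS2}. It gives asymptotic stability, with decay rates and scattering, for $p>2$ and perturbations that are small in a weighted space. It assumes that the linearized operator has no nonzero eigenvalues and no resonances. That this holds for all $\omega\in(0,1)$ is the defocusing half of \cite[Conjecture 1.1]{MMS2}, and it follows from Lemma \ref{lem:spec} below.

Less is known for large data. For $p=1$ and even data the equation is integrable. Deift and Park \cite{DP} studied the focusing case. Lee and Lenells \cite{LL} obtained the defocusing asymptotics for weighted data, assuming the solvability of a Riemann--Hilbert problem, which they verify near a soliton. Without integrability, attraction to solitary waves is known for nonlinearities concentrated at points, see Komech and Komech \cite{KK}. For the radial defocusing NLS with a potential in dimension $d\ge11$, Tao \cite{Tao} constructed a compact global attractor, without identifying it with the set of bound states. We know of no earlier result like Theorem \ref{thm:main} for a non-integrable NLS with a power nonlinearity and a trapping potential.

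The proof of Theorem \ref{thm:stab} follows the scheme of \cite{CM2}, which couples a virial inequality of Kowalczyk, Martel and Mu\~noz \cite{KMM} with Kato smoothing. We exclude embedded eigenvalues by a positivity argument in the spirit of Perelman \cite{Per} and Krieger and Schlag \cite{KS}. Theorem \ref{thm:main} is reduced to a Liouville theorem, a strategy going back to Martel and Merle \cite{MM}; see also \cite{Tao}. The Liouville theorem uses the observation in \cite{CM} that the commutator is positive on the orthogonal complement of the linear bound state.

Three further ingredients replace the smallness of the data. First, the time averaged density of a localized solution is log-convex on each half line, and hence bounded by $Q_0^2$. Second, a weight adapted to the ground state makes the commutator inequality valid for large remainders. Third, the one error term in that inequality is controlled on average by conservation of energy.

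\section{Proof of Theorem \ref{thm:stab}}\label{sec:stab}

\subsection{Notation and coordinates}

We write $Q=Q_\omega$, $V=Q^{2p}$, $\eta=\eta_1+\im\eta_2$ and
\[
L_-=H+\omega+V,\qquad L_+=L_-+2pV,\qquad \mathfrak h(y)=\|y'\|^2-2|y(0)|^2+\int V|y|^2 .
\]
Then $L_-Q=0$ and, for $0<\omega<1$, $L_+\partial_\omega Q=-Q$.

\begin{lemma}\label{lem:energy}
Let $0<\omega<1$, or $\omega=0$ and $p<2$.
\begin{enumerate}
\item If $\omega>0$, $y$ is bounded, $y'\in L^2$ and $\int yQ=0$, then $\mathfrak h(y)\ge0$.
\item Let $u\in H^1$ with $\|u\|^2=\|Q\|^2=M$. Set $z=M^{-1}\int uQ$ and $\xi=u-zQ$. Then $\|\xi\|^2=M(1-|z|^2)$ and
\begin{equation}\label{excess}
\mathcal E(u)-\mathcal E(Q)=\omega\|\xi\|^2+D,\qquad D:=\mathfrak h(\xi)+\int\mathcal R,
\end{equation}
where $\mathcal R=\Phi(|u|^2)-\Phi(Q^2)-V(|u|^2-Q^2)\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $c=y(0)/Q(0)$. Since $y-cQ$ vanishes at $0$ and $(H+V)Q=-\omega Q$, we have
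\[
0\le\mathfrak h(y-cQ)=\mathfrak h(y)-\omega|c|^2\|Q\|^2 .
\]
The second statement follows from $\mathfrak h(u)=-\omega|z|^2M+\mathfrak h(\xi)$, the identity $V=\Phi'(Q^2)$, and the convexity of $\Phi$.
\end{proof}

It follows that for $0<\omega<1$ we have $L_-\ge0$, $\ker L_-=\C Q$ and $L_+>0$. Hence
\begin{equation}\label{slope}
\<Q,\partial_\omega Q\>=-\<L_+\partial_\omega Q,\partial_\omega Q\><0 .
\end{equation}

Let $\sigma=\min\{2p,1\}$. For $q\ge0$ and $\eta\in\C$ define
\begin{gather*}
Z(q,\eta)=f(q+\eta)-f(q)-f'(q)\eta,\qquad W(q,\eta)=\frac q{2p}\Re Z(q,\eta),\\
F(q,\eta)=\frac{|q+\eta|^{2p+2}-q^{2p+2}}{2p+2}-q^{2p+1}\eta_1\ge0,
\end{gather*}
where $f'$ is the real differential of $f$. On bounded sets
\begin{equation}\label{Z}
|Z|\lesssim|\eta|^{1+\sigma},\qquad q|Z|\lesssim q^\sigma|\eta|^2 .
\end{equation}
The first bound holds because $f'$ is $\sigma$-H\"older. It implies the second when $|\eta|\ge q/2$. When $|\eta|\le q/2$, Taylor's formula gives $|Z|\lesssim q^{2p-1}|\eta|^2$.

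Fix $\omega_*\in(0,1)$ and set $\gamma=\sigma\sqrt{\omega_*}/4$. For $\omega$ near $\omega_*$ and $j\le2$, \eqref{Q} gives
\[
|\partial_\omega^jQ|+|\partial_x\partial_\omega^jQ|\lesssim\<x\>^jQ,\qquad Q^\sigma\lesssim e^{-3\gamma|x|}.
\]
Suppose that $\|e^{-\im\theta_0}u-Q_{\omega_0}\|_\gamma$ and $|\omega_0-\omega_*|$ are small. By \eqref{slope} and the implicit function theorem, there is a unique $(\theta,\omega)$ near $(\theta_0,\omega_0)$ such that
\begin{equation}\label{orth}
u=e^{\im\theta}(Q_\omega+\eta),\qquad\<\eta,Q_\omega\>=\<\eta,\im\partial_\omega Q_\omega\>=0 ,
\end{equation}
and $|\theta-\theta_0|+|\omega-\omega_0|\lesssim\|e^{-\im\theta_0}u-Q_{\omega_0}\|_\gamma$. Along a solution, $\theta$ and $\omega$ are $C^1$. With $\mathcal L_\omega\eta=L_+\eta_1+\im L_-\eta_2$, equation \eqref{nls} becomes
\begin{equation}\label{eta}
\im\dot\eta=\mathcal L_\omega\eta+Z(Q,\eta)+(\dot\theta-\omega)(Q+\eta)-\im\dot\omega\,\partial_\omega Q .
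\end{equation}
Pair \eqref{eta} with $\im Q$ and with $\partial_\omega Q$. By \eqref{orth} the term $\mathcal L_\omega\eta$ drops out, and the left hand side contributes $O(|\dot\omega|\|\eta\|_\gamma)$. If $\|u\|_{H^1}\le B$ and $\|\eta\|_\gamma$ is small, \eqref{slope} and \eqref{Z} give
\begin{equation}\label{mod}
|\dot\omega|+|\dot\theta-\omega|\lesssim\int\<x\>Q|Z|\lesssim_B\|\eta\|_\gamma^2 .
\end{equation}

\subsection{The commutator method}

For real $\psi$ with $\psi(0)=0$, put
\[
\Lambda_\psi=\psi\partial_x+\tfrac12\psi',\qquad I_\psi(v)=\tfrac12\<\im v,\Lambda_\psi v\>=\tfrac12\int\psi\Im(\bar vv_x).
\]
The operator $\Lambda_\psi$ is antisymmetric.

\begin{lemma}\label{lem:vir}
Let $\psi\in W^{2,\infty}$ with $\psi(0)=0$. If $v\in C_tH^1$ solves $\im\dot v=Hv+\Psi$ with $\Psi\in C_tL^2$, then
\begin{equation}\label{vir}
\frac d{dt}I_\psi(v)=\int\Big(\psi'|v_x|^2+\frac12\psi''\Re(\bar vv_x)\Big)-\psi'(0)|v(0)|^2+\<\Psi,\Lambda_\psi v\>.
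\end{equation}
If moreover $\psi$ is odd and nondecreasing, $q=cQ_\omega$ with $c\ge0$, and $\eta\in H^1$, then
\begin{equation}\label{nl}
\<f(q+\eta)-f(q),\Lambda_\psi\eta\>=p\int\big(\psi'F(q,\eta)+(2|\psi|k-\psi')W(q,\eta)\big).
\end{equation}
\end{lemma}
\begin{proof}
For $v\in C_tD(H)\cap C^1_tH^1$ we have $\frac d{dt}I_\psi(v)=\<\im\dot v,\Lambda_\psi v\>$, and \eqref{vir} follows by integrating by parts on each half line. In general, apply this to $(1+\varepsilon H)^{-1}v$ and let $\varepsilon\to0$.

Write a dot for the scalar product of $\C=\R^2$. Since $q\partial_qF=2pW$, we have
\[
\partial_xF=(f(q+\eta)-f(q))\cdot\eta_x-2pk\sgn(x)W .
\]
Since $F$ is homogeneous of degree $2p+2$, we also have $(f(q+\eta)-f(q))\cdot\eta=(2p+2)F-2pW$. These two identities give \eqref{nl}.
\end{proof}

\begin{remark}\label{rem:weights}
Both formulas, the first integrated in time, extend to weights with $0\le\psi'\lesssim\<x\>^N$ and $|\psi''|\lesssim\<x\>^N$. It suffices that $\<x\>^{N+1}$ times each of $v,\Psi,q,\eta$ be bounded in $L^2$. To see this, multiply $\psi'$ by cutoffs increasing to $1$. Use monotone convergence for $\int\psi'|v_x|^2$ and dominated convergence for the other terms.
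\end{remark}

We will also need the following resolvent bound, proved in the appendix.

\begin{lemma}\label{lem:res}
Let $\omega=\omega_*$. There is $C>0$ such that, for all $\lambda\in\R$ and all compactly supported $a,b\in D(H)$,
\[
\|a\|_\gamma+\|b\|_\gamma\le C\Big(\|L_+a-\lambda b\|_{L^1}+\|L_-b-\lambda a\|_{L^1}+\Big|\int aQ\Big|+\Big|\int b\,\partial_\omega Q\Big|\Big).
\]
\end{lemma}

Set $\psi_A(x)=\int_0^xe^{-2|y|/A}dy$. In the next estimate $\eta$ is required to be small only locally. This will matter in Sect.~\ref{sec:main}.

\begin{proposition}\label{prop:loc}
For each $B>0$ there are $A,\delta,C>0$ with the following property. Suppose that on $J=[t_1,t_2]$ a solution satisfies $\|u\|_{H^1}\le B$, \eqref{orth}, and $|\omega-\omega_*|+\|\eta\|_\gamma\le\delta$. Then
\begin{multline}\label{loc}
\int_J\big(\|\eta\|_\gamma^2+\|\eta_x\|_\gamma^2+|\dot\omega|+|\dot\theta-\omega|\big)dt\\
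\le C\big|I_{\psi_A}(\eta(t_2))-I_{\psi_A}(\eta(t_1))\big|+C\sup_J\|\eta\|_\gamma^2 .
\end{multline}
\end{proposition}
\begin{proof}
Let $A\ge2/\gamma$, $w=e^{-|x|/A}\eta$ and $X^2=\|w_x\|^2+\|\eta\|_\gamma^2$. Implicit constants are independent of $A$ and $\delta$. We have $|w(x)|\lesssim\<x\>^{1/2}X$, and therefore
\begin{equation}\label{X}
\begin{gathered}
\|\eta_x\|_\gamma+\|\eta_x\|_{L^2(|x|\le2A)}+A^{-1}\|\eta\|_{L^2(|x|\le2A)}\lesssim X,\\
\|e^{-\gamma|x|}\eta\|_{L^2(|x|\ge A)}\lesssim A^{-1/2}X .
\end{gathered}
\end{equation}

\emph{Step 1.} Apply \eqref{vir} to \eqref{eta} with $\psi=\psi_A$. The terms coming from $H$ equal
\[
\|w_x\|^2-(1+A^{-1})|w(0)|^2\ge\tfrac12\|w_x\|^2-C\|\eta\|_\gamma^2 .
\]
By \eqref{nl}, \eqref{Z}, $F\ge0$ and $|\psi_A|\le|x|$, the term $f(Q+\eta)-f(Q)$ contributes at least $-C\|\eta\|_\gamma^2$. Real multiples of $\eta$ contribute $0$. The remaining terms are $O(\|\eta\|_\gamma^3)$ by \eqref{mod}. Hence
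\begin{equation}\label{step1}
\int_JX^2\lesssim\big|I_{\psi_A}(\eta(t_2))-I_{\psi_A}(\eta(t_1))\big|+\int_J\|\eta\|_\gamma^2 .
\end{equation}

\emph{Step 2.} Let $\chi$ be a smooth cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\chi_A=\chi(\cdot/A)$, $\phi(t)=\min\{1,\operatorname{dist}(t,\R\setminus J)\}$ and $v=\phi\chi_A\eta$. Then $\im\dot v=\mathcal L_{\omega_*}v+\Psi$ on $\R\times\R$, where
\begin{align*}
\Psi={}&\im\dot\phi\chi_A\eta+\phi(2\chi_A'\eta_x+\chi_A''\eta)\\
&+\phi\chi_A\big[(\mathcal L_\omega-\mathcal L_{\omega_*})\eta+Z+(\dot\theta-\omega)(Q+\eta)-\im\dot\omega\partial_\omega Q\big].
\end{align*}
Let $o(1)$ denote quantities that tend to $0$ with $\delta$ for fixed $A$. By interpolation with the $H^1$ bound, $\|\eta\|_{L^\infty(|x|\le2A)}=o(1)$. So \eqref{Z}, \eqref{mod} and \eqref{X} give
\[
\|\Psi\|\lesssim e^{2\gamma A}|\dot\phi|\,\|\eta\|_\gamma+(A^{-1}+o(1))X .
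\]
By \eqref{orth} we also have
\[
|\<v,Q_{\omega_*}\>|+|\<v,\im\partial_\omega Q_{\omega_*}\>|\lesssim(e^{-\gamma A}+\delta)X .
\]

Take the Fourier transform in $t$, and set $a=\hat v_1(\lambda)$ and $b=-\im\hat v_2(\lambda)$. Then $L_+a-\lambda b=-\hat\Psi_1$ and $L_-b-\lambda a=\im\hat\Psi_2$. Because of the support, $\|\hat\Psi_j\|_{L^1}\le2A^{1/2}\|\hat\Psi_j\|$. Lemma \ref{lem:res}, Plancherel's theorem and the last bound in \eqref{X} yield
\[
\int_J\|\eta\|_\gamma^2\le C\big(A^{-1}+o(1)\big)\int_JX^2+C_A\sup_J\|\eta\|_\gamma^2 .
\]
Insert this in \eqref{step1}, and choose first $A$ large and then $\delta$ small. The conclusion follows from \eqref{X} and \eqref{mod}.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:stab}}

By \eqref{slope} there is $\omega_0=\omega_*+O(\epsilon)$ with $\|Q_{\omega_0}\|=\|u_0\|$. Since $Q_{\omega_0}$ is a critical point of $\mathcal E+\omega_0\|\cdot\|^2$, we have $\mathcal E(u)-\mathcal E(Q_{\omega_0})\lesssim\epsilon^2$. Lemma \ref{lem:energy} then gives $\|\xi\|_{H^1}^2+1-|z|^2\lesssim\epsilon^2$ at all times.

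Thus \eqref{orth} holds for all $t$, with $|\omega-\omega_*|+\|\eta\|_{H^1}\lesssim\epsilon$, and \eqref{loc} gives \eqref{int}. The function $\|\eta(t)\|_\gamma^2$ is integrable and, by \eqref{eta}, has a bounded derivative. So it tends to $0$. With the $H^1$ bound, this gives locally uniform convergence. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{The limit solutions are localized}

In this subsection $p\le1$, $u$ is any solution of \eqref{nls}, and constants may depend on $p$ and $u$. The radius $R$ is always a power of $2$. Set
\[
m_R(u)=\frac1R\int_{R\le|x|\le2R}\big(|u_x|^2+|u|^{2p+2}\big),\qquad\tau_R=R^{1+\frac1p},\qquad e_R=R^{-\frac1{2p}}.
\]
Choose an even $\phi\ge0$ in $C_c^\infty$, supported in $\frac12\le|x|\le4$ and positive on $1\le|x|\le2$, with $\int_0^\infty\phi=1$ and $|\phi''|\lesssim\phi^{1/(p+1)}$. A normalized high power of a cutoff will do. Let
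\[
\Psi_R(x)=\int_0^{x/R}\phi,\qquad P_R(t)=I_{\Psi_R}(u(t)).
\]
Then $|P_R|\lesssim1$. We use \eqref{vir}, \eqref{nl} with $q=0$, and Young's inequality for the term $-\frac14\int\Psi_R'''|u|^2$. This gives
\begin{equation}\label{mor}
\dot P_R\ge c\,m_R(u)-CR^{-2-\frac2p}.
\end{equation}

\begin{lemma}\label{lem:ell}
There is $\ell\in\R$ such that $\limsup_{t\to+\infty}|P_R(t)-\ell|\lesssim e_R$ for all $R\ge2$.
\end{lemma}
\begin{proof}
By \eqref{mor}, $P_R$ decreases by at most $Ce_R$ over any time interval of length $O(\tau_R)$, and the integral of $m_R$ over such an interval is $O(1)$. Moreover
\[
|P_R-P_{2R}|^2\lesssim R\,(m_{R/2}+m_R+m_{2R}+m_{4R}).
\]
So every interval of length $\tau_R$ contains a time at which $|P_R-P_{2R}|\lesssim(R/\tau_R)^{1/2}=e_R$.

We use this repeatedly to pass from $R$ to $2R$, $4R$, and so on, moving either forward or backward in time. The errors and the time shifts form geometric series. Thus, for any $t$ and any $R'>R$, there are $s_-\in[t-\tau_{R'},t]$ and $s_+\in[t,t+\tau_{R'}]$ with
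\[
P_{R'}(s_-)-Ce_R\le P_R(t)\le P_{R'}(s_+)+Ce_R .
\]

Let $\ell=\liminf_{R'\to\infty}P_{R'}(2\tau_{R'})$. Fix $t\ge0$ and take $\tau_{R'}\ge t$. Then $0\le s_+\le2\tau_{R'}$, so $P_R(t)\le P_{R'}(2\tau_{R'})+Ce_R$. Hence $P_R(t)\le\ell+Ce_R$.

For the lower bound, let $t$ be large and choose $R'$ with $3\tau_{R'}\le t<3\tau_{2R'}$. Then $2\tau_{R'}\le s_-\lesssim\tau_{R'}$, so $P_R(t)\ge P_{R'}(2\tau_{R'})-Ce_R$. Since $R'\to\infty$ with $t$, the lemma follows.
\end{proof}

The function $u$ is bounded in $L^\infty_tH^1\cap W_t^{1,\infty}H^{-1}$. So every sequence $t_j\to+\infty$ has a subsequence along which $u(t_j+\cdot)\to U$, locally uniformly on $\R^2$ and weakly in $H^1$ at each time. The limit solves \eqref{nls}. Uniqueness holds in this class by an $L^2$ estimate, so $U\in C(\R,H^1)$. We call $U$ a \emph{limit solution}.

\begin{lemma}\label{lem:decay}
For every limit solution and all large $R$,
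\[
\sup_{t\in\R}\int_{R\le|x|\le2R}|U(t)|^2\lesssim R^{1-\frac1{4p}} .
\]
\end{lemma}
\begin{proof}
By \eqref{mor}, Lemma \ref{lem:ell} and lower semicontinuity, $\int_s^{s+1}m_R(U)\,dt\lesssim e_R$ for all $s$. Let $m=(m_{R/2}+m_R+m_{2R})(U)$. Let $\chi$ be a cutoff equal to $1$ on $R\le|x|\le2R$, supported in $R/2\le|x|\le4R$, with $|\chi'|\lesssim R^{-1}$. Then
\[
\int\chi|U|^2\lesssim R\,m^{\frac1{p+1}},\qquad\Big|\frac d{dt}\int\chi|U|^2\Big|=2\Big|\int\chi'\Im(\bar UU_x)\Big|\lesssim m^{\frac12}.
\]
Integrating over $[s,s+1]$ gives $\sup_t\int\chi|U|^2\lesssim Re_R^{1/(p+1)}+e_R^{1/2}\lesssim R^{1-\frac1{4p}}$.
\end{proof}

\subsection{A Liouville theorem: a priori bounds}

\begin{proposition}\label{prop:liou}
There are $N\ge2$ and $p_1>0$ with the following property. If $p\le p_1$ and $U\ne0$ is a solution with $\sup_t\|\<x\>^{N+1}U(t)\|<\infty$, then $U=e^{\im(\omega t+\theta)}Q_\omega$ for some $\omega\in[0,1)$ and $\theta\in\R$.
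\end{proposition}

The proof occupies this subsection and the next two. We assume $p\le1/32$. \emph{Until the end of the proof, all constants are independent of $p$ and $U$.}

Let $n_T=T^{-1}\int_0^T|U|^2dt$. Then $|\partial_x\sqrt{n_T}|^2\le T^{-1}\int_0^T|U_x|^2dt$. Choose $T_j\to\infty$ such that $\sqrt{n_{T_j}}\to\sqrt n$ weakly in $H^1$ and locally uniformly. For bounded continuous $h(t)$, let $\E h$ be the limit of $T_j^{-1}\int_0^{T_j}h$ along a fixed free ultrafilter. Then $\E$ is a positive linear functional with $\E1=1$. By the assumed decay, $\int n=\|U\|^2$ and $\int x^2n=\E\|xU\|^2$.

\begin{lemma}\label{lem:n}
The function $n$ is positive and satisfies
\begin{equation}\label{n}
n(x)^{-\frac p2}\ge n(0)^{-\frac p2}+\frac{p|x|}{\sqrt{p+1}},\qquad n(0)^p\le p+1 .
\end{equation}
In particular $n\le Q_0^2$.
\end{lemma}
\begin{proof}
Average \eqref{vir} for $v=U$, with $\psi'$ an arbitrary nonnegative test function. By lower semicontinuity and Jensen's inequality we obtain, in distributions on $\R$,
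\begin{equation}\label{nineq}
n''+4n(0)\delta\ge4\big((\sqrt n)'\big)^2+\frac{2p}{p+1}n^{p+1}.
\end{equation}
Thus $n$ is convex on each half line. Being integrable, it is nonincreasing in $|x|$, and so $n(0)>0$.

Where $n>0$ and $x\neq0$, \eqref{nineq} says that $(\log n)''\ge\frac{2p}{p+1}n^p$. A convex function cannot tend to $-\infty$ at a finite point, so $n>0$ everywhere.

On $x>0$, the function $\kappa=-n'/(2n)$ is positive and nonincreasing, with $\kappa'\le-\frac p{p+1}n^p$. Also $(n^p)'=-2p\kappa n^p$. So $\kappa^2-n^p/(p+1)$ is nonincreasing, and its limit at infinity is nonnegative. Hence
\[
\kappa^2\ge\frac{n^p}{p+1},\qquad (n^{-p/2})'=p\kappa n^{-p/2}\ge\frac p{\sqrt{p+1}} .
\]
The same holds on $x<0$ after reflection. At the origin, \eqref{nineq} gives $n'(0^+)-n'(0^-)\ge-4n(0)$. So one of the two values of $\kappa$ at $0$ is at most $1$, and $n(0)^p\le p+1$. Finally, $Q_0^{-p}=(1+p|x|)/\sqrt{p+1}$.
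\end{proof}

In particular $\|U\|\le\|Q_0\|$. By continuity there is $\omega\in[0,1)$ such that $Q=Q_\omega$ has the same mass as $U$. \emph{We now divide both $U$ and $Q$ by $Q(0)$}, and keep the same names. This multiplies $f$ and $\Phi$ by
\[
\mu=(p+1)(1-\omega)\in(0,2].
\]
It leaves $k$ and $V$ unchanged, so that now $V=\mu Q^{2p}$. Formula \eqref{excess} still holds. The right hand side of \eqref{nl} acquires a factor $\mu$, with $F$ and $W$ as before. By \eqref{k},
\begin{equation}\label{Qb}
e^{-|x|}\le Q\le(1+p|x|)^{-1/p},\qquad 1\le M:=\|Q\|^2\le C .
\end{equation}

Averaging \eqref{vir} with $\psi=x$ gives $\E\|U_x\|^2\le\E|U(t,0)|^2\le(M\,\E\|U_x\|^2)^{1/2}$. So $\E\|U_x\|^2\le M$. The energy is constant in time, so it equals its average and is at most $C$. It follows that
\begin{equation}\label{apriori}
\sup_t\|U(t)\|_{H^1}\le C .
\end{equation}
In the new normalization, \eqref{n} gives $n(x)\le C(1+p\sqrt{\mu/2}\,|x|)^{-2/p}$. Hence $\int x^2n\lesssim\mu^{-3/2}$.

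We decompose
\[
U=zQ+\eta,\qquad\int\eta Q=0,\qquad a=\|\eta\|^2=M(1-|z|^2),\qquad b=\|\eta_x\| .
\]
Then $|z|\le1$, $a+b\le C$, and
\begin{equation}\label{moment}
\E\|x\eta\|^2\lesssim\mu^{-3/2}.
\end{equation}
The orthogonality condition can be written as
\[
\eta(0)\int Q=-\int_0^\infty\big(\eta'(x)-\eta'(-x)\big)\int_x^\infty Q(y)\,dy\,dx .
\]
By \eqref{Qb} and the Cauchy--Schwarz inequality,
\begin{equation}\label{trace}
|\eta(0)|^2\le\frac{b^2}{2(1-p)^2(2-3p)}\le\frac{b^2}3,\qquad\text{and hence}\quad|\eta(x)|\lesssim\<x\>^{1/2}b .
\end{equation}
Since $(H+V)Q=-\omega Q$, the equation for $\eta$ is
\begin{equation}\label{eta2}
\im\dot\eta=H\eta+\big[f(zQ+\eta)-f(zQ)\big]+(|z|^{2p}-1)zVQ-\frac\beta MQ,
\end{equation}
where $\beta=\int(f(U)-VU)Q$.

\subsection{The commutator method for a large remainder}

The function $W$ in \eqref{nl} is positive for $|\eta|\ll q$, but it takes negative values for $|\eta|\gg q$. We will compensate for this with a total derivative built from
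\[
\Theta(q,\eta)=|\eta|^2(1+|h|^2)^{-1/4},\qquad h=\eta/q,\quad q>0 .
\]
This function satisfies
\[
q\partial_q\Theta=\frac{|h|^2}{2(1+|h|^2)}\Theta,\qquad|\nabla_\eta\Theta|^2\le4\Theta .
\]

\begin{lemma}\label{lem:elem}
There are absolute constants $c,K>0$, with $K\ge1$, such that for all $p\le1/32$
\[
F\ge c\,(q^{2p}+|\eta|^{2p})|\eta|^2,\qquad|W|\le Kq^{2p}\Theta,\qquad2W+Kq^{2p+1}\partial_q\Theta\ge\tfrac12q^{2p}\Theta .
\]
\end{lemma}
\begin{proof}
Taylor's formula gives $F\ge|\eta|^2\int_0^1(1-s)|q+s\eta|^{2p}ds$. Outside a set of $s$ of measure at most $1/25$, we have $|q+s\eta|\ge\max\{q,|\eta|\}/100$. This proves the first bound.

Next,
\[
q^{-2p-2}W=\frac{|1+h|^{2p}-1}{2p}\,(1+\Re h)-\Re h .
\]
Uniformly in $p$, this equals $\frac12|h|^2+p(\Re h)^2+O(|h|^3)$ near $h=0$, and it is $O(1+|h|^{3/2})$ everywhere. This gives the second bound. It also gives $2W\ge\frac12q^{2p}\Theta$ for $|h|\le h_0$, with $h_0>0$ absolute. For $|h|\ge h_0$ we have $q\partial_q\Theta\gtrsim\Theta$, so the third bound follows after enlarging $K$.
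\end{proof}

We now fix
\[
N=64K^2,\qquad\psi(x)=\int_0^xk^{-N},\qquad\Lambda=\Lambda_\psi,
\]
and assume that $p\le1/(2N)$. By \eqref{k} and \eqref{Qb},
\begin{equation}\label{psi0}
1\le\psi'\le(1+p|x|)^N,\qquad|\psi|\le|x|\psi',\qquad\psi'Q\lesssim\<x\>^{-16}.
\end{equation}
For small $p$, Remark \ref{rem:weights} applies to this weight, and $I_\psi(\eta)$ is bounded in time.

\begin{claim}\label{cl:psi}
We have
\[
|\psi''|\le Np\sqrt V\psi',\qquad pV|\psi|\le\frac{2k\psi'}N,\qquad\frac{k|\psi|}{\psi'}\ge\frac12\min\Big\{\frac1{(N+1)p},\log(1+|x|)\Big\}.
\]
\end{claim}
\begin{proof}
Let $x>0$ and $\nu=-k'/k=p(k-\omega/k)$. Then $\nu$ is positive and decreasing, and
\[
\nu\le pk,\qquad\nu^2\le p^2V,\qquad pV=(p+1)\nu k,\qquad\psi''=N\nu\psi' .
\]
This gives the first bound. The second follows from $\psi(x)=\int_0^x\psi''/(N\nu)\le\psi'(x)/(N\nu(x))$.

Finally, $y=k\psi/\psi'$ satisfies $y(0)=0$ and $y'=k-(N+1)\nu y$. So $y'\ge k/2\ge\frac1{2(1+x)}$ whenever $y\le\frac1{2(N+1)p}$. This gives the third bound.
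\end{proof}

The next two claims concern a fixed time. By gauge invariance we may assume in their proofs that $z\ge0$, and we write $q=zQ$.

\begin{claim}\label{cl:nl}
For small $p$,
\begin{multline*}
\<f(zQ+\eta)-f(zQ),\Lambda\eta\>\ge cp\int\psi'(V+\mu|\eta|^{2p})|\eta|^2\\
-\frac18\int\psi'|\eta_x|^2-Cp\mu(b^2+ab).
\end{multline*}
\end{claim}
\begin{proof}
Suppose first that $z>0$, and let $\rho=p\mu\psi q^{2p}$. Then $\rho'\le p\mu q^{2p}\psi'$, and $|\rho|\le2k\psi'/N$ by Claim \ref{cl:psi}. Integrating $\partial_x(\rho\Theta)$ over $\R$ gives
\[
\int|\rho|k\,q\partial_q\Theta=\int\rho'\Theta+\int\rho\,\nabla_\eta\Theta\cdot\eta_x .
\]
By the choice of $N$,
\[
K|\rho||\nabla_\eta\Theta||\eta_x|\le\tfrac18\psi'|\eta_x|^2+8K^2\frac{\rho^2\Theta}{\psi'}\le\tfrac18\psi'|\eta_x|^2+\tfrac14|\rho|k\Theta .
\]
By Lemma \ref{lem:elem}, $2p\mu|\psi|kW\ge\frac12|\rho|k\Theta-K|\rho|k\,q\partial_q\Theta$. So \eqref{nl} shows that the left hand side of the claim is at least
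\[
p\mu\int\psi'F-\frac18\int\psi'|\eta_x|^2+p\mu\int\psi'q^{2p}\Theta\Big(\frac{k|\psi|}{4\psi'}-2K\Big).
\]
By Claim \ref{cl:psi}, for small $p$ the last integrand is nonnegative outside a fixed bounded interval. By \eqref{trace}, the last term is therefore at least $-Cp\mu b^2$. If $z=0$, then $W=0$ and the same lower bound is immediate.

In view of Lemma \ref{lem:elem}, it remains to prove that
\[
\int\psi'V|\eta|^2\le2\mu\int\psi'(q^{2p}+|\eta|^{2p})|\eta|^2+C\mu ab .
\]
This is clear if $z\ge1/2$. If $z\le1/2$, then $a\ge3/4$. Where $|\eta|\ge Q$ we have $V\le\mu|\eta|^{2p}$. The region where $|\eta|\le Q$ contributes at most $\mu\int\psi'Q|\eta|\lesssim\mu b\lesssim\mu ab$.
\end{proof}

\begin{claim}\label{cl:beta}
The last two terms of \eqref{eta2}, paired with $\Lambda\eta$, are $O(p\mu(b^2+ab))$.
\end{claim}
\begin{proof}
By \eqref{trace} and \eqref{psi0}, $\int|\Lambda Q||\eta|\lesssim b$ and $\int|\Lambda(VQ)||\eta|\lesssim\mu b$. Also $|z|(1-|z|^{2p})\le2p(1-|z|)\le2pa$. So it is enough to show that $|\beta|\lesssim p\mu(a+b)$.

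We may assume that $b>0$. Let $m=\max\{z,b\}\le C$. Since $\int\eta Q=0$,
\[
\beta=\int\big(f(q+\eta)-f(q)-\mu m^{2p}\eta\big)Q+\int(\mu-V)\eta Q+(z^{2p}-1)z\int VQ^2 .
\]
The last term is $O(p\mu a)$. The second is $O(p\mu b)$, because $|\mu-V|\le2p\mu|x|$.

For the first term, note that for $0<|y|\le C$ we have, in operator norm,
\[
|f'(y)-\mu m^{2p}|\lesssim p\mu\big(1+|\log(|y|/m)|\big).
\]
Put $d=\max\{q,|\eta|\}$. Since the logarithm is locally integrable, we have $\int_0^1|\log(|q+s\eta|/d)|\,ds\le C$. Together with \eqref{apriori}, this gives
\[
|f(q+\eta)-f(q)-\mu m^{2p}\eta|\lesssim p\mu\big(1+|\log(d/m)|\big)|\eta| .
\]
By \eqref{trace}, $d/m\lesssim\<x\>^{1/2}$. If $m=z$, then $d/m\ge e^{-|x|}$. If $m=b$, then $|\eta|\log_+(m/d)\le|\eta|\log_+(b/|\eta|)\le b$. In both cases the last display is $O(p\mu\<x\>^{3/2}b)$. So the first term in $\beta$ is $O(p\mu b)$.
\end{proof}

\subsection{Closure of the estimates and proof of Proposition \ref{prop:liou}}

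Apply \eqref{vir} to \eqref{eta2}. By \eqref{trace} and Claim \ref{cl:psi}, the terms coming from $H$ are at least
\[
\Big(1-\frac13-\frac18\Big)\int\psi'|\eta_x|^2-\frac{N^2p^2}2\int\psi'V|\eta|^2 .
\]
Add Claims \ref{cl:nl} and \ref{cl:beta}, take $p$ small, and use $\psi'\ge1$. We obtain
\[
\frac d{dt}I_\psi(\eta)\ge c\,\mathcal C-Cp\mu ab,\qquad\mathcal C:=b^2+p\int(V+\mu|\eta|^{2p})|\eta|^2 .
\]
Since $I_\psi(\eta)$ is bounded,
\begin{equation}\label{avg}
\E\mathcal C\lesssim p\mu\,(\E a^2)^{1/2}(\E\mathcal C)^{1/2}.
\end{equation}
The quantity $a$ is not localized in space, and $\mathcal C$ does not control it at a fixed time. Conservation of energy supplies a bound on average.

\begin{lemma}\label{lem:a}
For small $p$ we have $\E a^2\lesssim p^{-1}\mu^{-3/2}\,\E\mathcal C$.
\end{lemma}
\begin{proof}
By \eqref{excess}, $\Delta:=\omega a(t)+D(t)$ does not depend on $t$. We claim that
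\begin{equation}\label{D}
\tfrac13b^2\le D\lesssim p^{-1}\mathcal C+p\mu a^2 .
\end{equation}
The lower bound follows from \eqref{trace}. For the upper bound we estimate $\mathcal R$. Where $|\eta|\ge Q$ we have $\mathcal R\lesssim\mu|\eta|^{2p+2}$. Where $|\eta|\le Q$ we have $|U|\le2Q$, and so
\[
\mathcal R=VQ^2\int_1^{|U|^2/Q^2}(s^p-1)\,ds\lesssim pV(|U|-Q)^2\lesssim pV|\eta|^2+p\mu a^2Q^2 .
\]
This proves \eqref{D}. We will also use the uncertainty inequality $a\le2\|x\eta\|\,b$.

\emph{Case 1: $\E D\le\omega\E a$.} If $\omega=0$, then $\Delta=0$, so $b\equiv0$ and $a\equiv0$. Otherwise $a(t)\le\Delta/\omega\le2\E a$ for all $t$. By \eqref{moment},
\[
\E a^2\le2(\E a)^2\le8\,\E\|x\eta\|^2\,\E b^2\lesssim\mu^{-3/2}\E\mathcal C .
\]

\emph{Case 2: $\E D>\omega\E a$.} Now $b(t)^2\le3\Delta\le6\E D$ for all $t$. By \eqref{moment},
\begin{equation}\label{case2}
\E a^2\lesssim\mu^{-3/2}\E D .
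\end{equation}
If $\omega\le1/2$, then $\mu\ge1/2$ and \eqref{case2} gives $\E a^2\lesssim\E D$. If $\omega\ge1/2$, then $\E a^2\le M\E a\le2M\E D$. In both cases \eqref{D} gives $\E D\lesssim p^{-1}\E\mathcal C+p\,\E D$. For small $p$ we deduce that $\E D\lesssim p^{-1}\E\mathcal C$, and \eqref{case2} finishes the proof.
\end{proof}

By \eqref{avg} and Lemma \ref{lem:a}, $\E\mathcal C\le Cp^{1/2}\mu^{1/4}\E\mathcal C$. For small $p$ this forces $\E\mathcal C=0$. Then $\E a^2=0$ and $\E D=0$, so $\Delta=0$. By \eqref{D}, $\eta(t)=0$ for all $t$. Thus $U=z(t)Q$ with $|z|=1$, and the equation gives $\dot z=\im\omega z$. This proves Proposition \ref{prop:liou}. \qed

\subsection{Completion of the proof of Theorem \ref{thm:main}}

We return to the original normalization. Choose $p_0\le p_1$ such that $1/(4p_0)>2N+3$. By Lemma \ref{lem:decay} and Proposition \ref{prop:liou}, every sequence $t_j\to+\infty$ has a subsequence along which $u(t_j)$ converges locally uniformly to some $e^{\im\theta}Q_\omega$ with $\omega\in[0,1]$.

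The number $Q_\omega(0)$ is strictly decreasing in $\omega$. So \eqref{conv} holds, with $\theta(t)=\arg u(t,0)$, as soon as $|u(t,0)|$ converges. Suppose that it does not. Then its limit points form an interval whose interior contains $Q_{\omega_*}(0)$ for some $\omega_*\in(0,1)$. Take $A$ and $\delta$ from Proposition \ref{prop:loc}, with $B=\sup_t\|u\|_{H^1}$.

For a small fixed $\delta'<\delta/2$, there are intervals $J_j=[t_j,t_j']$ with $t_j\to\infty$ on which $|u(t,0)|$ goes from $Q_{\omega_*+\delta'}(0)$ to $Q_{\omega_*-\delta'}(0)$ and stays between these two values. For large $j$, the decomposition \eqref{orth} holds on $J_j$, with
\begin{equation}\label{cross}
\sup_{J_j}|\omega-\omega_*|\le\frac\delta2,\qquad\sup_{J_j}\|\eta\|_\gamma\to0,\qquad\omega(t_j)-\omega(t_j')\to2\delta' .
\end{equation}

Let $t\to\infty$ within $\bigcup_jJ_j$. Then $\eta(t)$ is bounded in $H^1$ and tends to $0$ locally uniformly. For fixed $R$, the function $\psi_A-\frac A2\Psi_R$ decays exponentially, and
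\[
\Im(\bar uu_x)-\Im(\bar\eta\eta_x)=\Im(Q\eta_x+\bar\eta Q_x).
\]
Therefore $I_{\psi_A}(\eta(t))-\frac A2P_R(t)\to0$. Since $R$ is arbitrary, Lemma \ref{lem:ell} gives $I_{\psi_A}(\eta(t))\to A\ell/2$.

Now \eqref{loc} yields $\int_{J_j}|\dot\omega|\to0$, which contradicts \eqref{cross}. This proves \eqref{conv}.

If $0<\omega_+<1$, apply \eqref{loc} with $\omega_*=\omega_+$ on $[T,T']$, with $T$ large, and let $T'\to\infty$. Finally, $2|u(t,0)|^2\ge-\mathcal E(u_0)$ for all $t$, so negative energy excludes $\omega_+=1$. \qed

\section{Proof of Theorem \ref{thm:small}}\label{sec:small}

Here $g$ satisfies \eqref{gen} and $\sigma=\min\{2p,1\}$. The differential $f'$ is still $\sigma$-H\"older near $0$, and \eqref{Z} still holds there. We use \eqref{CMest} with $\gamma=\sigma\min\{\gamma_0,1/2\}/4$. The remainder $\xi$ solves
\[
\im\dot\xi=H\xi+f(Q[z]+\xi)-f(Q[z])-\im DQ[z](\dot z+\im Ez).
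\]
Pairing with $\varphi$ and $\im\varphi$ gives $|\dot z+\im Ez|\lesssim\|\xi\|_\gamma$. Now pair with $\im\xi$. We have $\<H\xi+f(\xi),\im\xi\>=0$ and
\[
|f(Q[z]+\xi)-f(Q[z])-f(\xi)|\lesssim|Q[z]|^\sigma|\xi| .
\]
Hence $\big|\frac d{dt}\|\xi\|^2\big|\lesssim\|\xi\|_\gamma^2$, and $\|\xi(t)\|$ converges.

Also $\|\xi(t)\|_\gamma\to0$, since its square is integrable and has a bounded derivative. By conservation of mass,
\[
\|Q[z]\|^2=\|u_0\|^2-\|\xi\|^2-2\<Q[z],\xi\>
\]
converges. Since $\frac d{dr}\|Q[r]\|^2=2r(1+O(r^{2p}))>0$ for small $r>0$, it follows that $|z(t)|$ has a limit $r_+$.

Suppose that $r_+>0$. For $r$ near $r_+$, let $Q=Q[r]$, $s=Q(0)$ and $\omega=-E(r^2)$. Since $ds/dr>0$, we can use $s$ as the parameter. Let $G$ be the primitive of $g$ that vanishes at $0$. The first integral of the stationary equation and the jump condition show that $Q$ is even and positive, with
\[
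\omega=1-\frac{G(s^2)}{s^2},\qquad\partial_x\log Q=-\Big(\omega+\frac{G(Q^2)}{Q^2}\Big)^{1/2}\quad(x>0).
\]
By \eqref{gen}, the first two derivatives of the last expression with respect to $\log Q$ are $O(Q^{2p})$, and so they decay exponentially in $x$. Differentiating in $s$, we find that $Q$ is $C^2$ in $s$, with $|\partial_s^jQ|\lesssim\<x\>^jQ$ for $j\le2$.

Moreover $\<Q,\partial_sQ\>>0$. The linearized operators, now with potentials $g(Q^2)$ and $g(Q^2)+2g'(Q^2)Q^2$, satisfy $L_-Q=0$ and $L_+\partial_sQ=-\omega'(s)Q$. So the derivation of \eqref{orth}--\eqref{mod} applies, with $\partial_s$ in place of $\partial_\omega$. For large $t$ it gives $u=e^{\im\theta}(Q[r]+\eta)$, with $\<\eta,Q\>=\<\eta,\im\partial_sQ\>=0$ and
\[
|re^{\im\theta}-z|+\|\eta\|_\gamma\lesssim\|\xi\|_\gamma,\qquad|\dot s|+|\dot\theta-\omega|\lesssim\|\eta\|_\gamma^2 .
\]
The last quantity is integrable in time by \eqref{CMest}. The theorem follows with $\tilde z=re^{\im\theta}$ and $\tilde\eta=e^{\im\theta}\eta$. \qed

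\appendix
\section{Appendix}

We prove Lemma \ref{lem:res}. Throughout, \eqref{power} holds and $0<\omega<1$. If $L_+a-\lambda b=\Psi_+$ and $L_-b-\lambda a=\Psi_-$, then $y_\pm=a\pm b$ satisfy
\begin{equation}\label{diag}
(H+s_\pm^2)y_\pm=G_\pm:=\Psi_+\pm\Psi_--(2p+1)Va\mp Vb,\qquad s_\pm^2=\omega\mp\lambda .
\end{equation}
Replacing $b$ by $-b$, we may always assume that $\lambda\ge0$.

\begin{lemma}\label{lem:spec}
Let $\lambda\ge0$, and let $(a,b)$ be a bounded solution of $L_+a=\lambda b$, $L_-b=\lambda a$. If $\lambda\ne\omega$, assume also that $(a,b)\to0$ as $|x|\to\infty$. Then $a=0$ and $b\in\C Q$. If $\lambda>0$, then $b=0$.
\end{lemma}
\begin{proof}
We may assume that $a$ and $b$ are real. If $\lambda>0$, then $\lambda\int aQ=\int bL_-Q=0$.

\emph{Case $\lambda\le\omega$.} By \eqref{diag}, the functions $y_\pm'$ and $y_-$ decay exponentially. So does $y_+$ if $\lambda<\omega$. For $\lambda=0$ the conclusion follows from $L_+>0$ and $\ker L_-=\C Q$.

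For $\lambda>0$, write $b=b^\perp+cQ$ with $\int b^\perp Q=0$. Multiply the two equations by $a$ and $b^\perp$ and add them. We obtain
\[
\mathfrak h(a)+\mathfrak h(b^\perp)+\int\Big(2pVa^2+\lambda(a-b^\perp)^2+(\omega-\lambda)\big(a^2+(b^\perp)^2\big)\Big)=0 .
\]
All the terms are finite, also when $\lambda=\omega$. They are nonnegative by Lemma \ref{lem:energy}. So $a=0$, and then $b=0$.

\emph{Case $\lambda>\omega$.} On $x>0$, \eqref{diag} is an integrable perturbation of a constant coefficient system with the four distinct exponents $\pm s_+\in\im\R$ and $\pm s_-\in\R$. By Levinson's theorem \cite[Ch.~3, Theorem 8.1]{CL}, it has a basis of solutions that are asymptotic, with their derivatives, to those of the unperturbed system.

A solution tending to $0$ is therefore a multiple of the one with $(y_+,y_-)=e^{-s_-x}((0,1)+o(1))$, where $s_->0$. For that solution, $a$ and $\tilde b=-b$ are positive and decreasing near $+\infty$. They satisfy
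\[
a''=(\omega+(2p+1)V)a+\lambda\tilde b,\qquad\tilde b''=(\omega+V)\tilde b+\lambda a .
\]
All the coefficients are positive, so both functions remain positive and decreasing on $[0,\infty)$. The same argument applies on $x<0$.

Since $a$ is continuous at $0$, either the solution vanishes identically or $a$ has a strict constant sign on $\R$. The second alternative contradicts $\int aQ=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:res}]
Suppose that the estimate fails. Then there are $\lambda_j\ge0$ and compactly supported $(a_j,b_j)$ with $\|a_j\|_\gamma+\|b_j\|_\gamma=1$ for which the right hand side tends to $0$. Since $V\lesssim e^{-3\gamma|x|}$, in \eqref{diag} we have
\[
\|G_\pm\|_{L^1(|x|\ge r)}\le Ce^{-2\gamma r}+o(1)\quad\text{uniformly in }r\ge0 .
\]

Let $(y,s,G)$ be either of the two triples in \eqref{diag}, with $\Re s\ge0$. Since $y$ has compact support,
\[
(y'+sy)(x)=\int_x^\infty e^{-s(t-x)}G(t)\,dt\qquad(x>0),
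\]
and a symmetric formula holds for $x<0$. Hence
\begin{equation}\label{rad}
|y'(x)+s\sgn(x)y(x)|\le Ce^{-2\gamma|x|}+o(1).
\end{equation}
If $s$ is imaginary, this holds for both $s$ and $-s$. The jump condition then gives $|(s-1)y(0)|\le C$. Integrating \eqref{rad} gives
\[
|y(x)-e^{-s|x|}y(0)|\le C\min\{|x|,1/\Re s\}.
\]

Suppose that $\lambda_j\to\infty$ along a subsequence. Then these bounds give $\|y_\pm\|_{L^\infty}\lesssim|s_\pm|^{-1}\to0$, which contradicts the normalization.

Otherwise we may assume that $\lambda_j\to\lambda$. The last display and the normalization show that $y_\pm(0)$ is bounded, so $|y_\pm|+|y_\pm'|\lesssim\<x\>$. A subsequence of $(a_j,b_j)$ then converges, locally uniformly and in the norm $\|\cdot\|_\gamma$, to some $(a,b)\ne0$. The limit solves the homogeneous system and satisfies $\int b\,\partial_\omega Q=0$. It also satisfies \eqref{rad} without the term $o(1)$, and with both signs of $s_+$ if $\lambda>\omega$.

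Consequently $y_-\to0$ at infinity. Likewise $y_+\to0$ if $\lambda\ne\omega$, and $y_+$ is bounded if $\lambda=\omega$. By Lemma \ref{lem:spec}, $(a,b)=(0,cQ)$. By \eqref{slope}, $c=0$. This is a contradiction.
\end{proof}

\end{document}
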